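\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ren}{\mathbb{R}^N}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\pf}{\noindent{\sl Proof.} }
\newcommand{\head}[1]{\medskip\noindent{\sc #1}}

\begin{document}
\title{\textbf{Anomalous self-similarity and extinction behaviour
for the fractional fast diffusion equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the nonnegative solutions of
$\partial_tu+(-\Delta)^s(u^m)=0$ in $\ren$ vanish at their extinction time $T$,
for $0<s<1$ and $\frac{N-2s}{N+2s}<m<\frac{N-2s}{N}$. There is a self-similar
solution $(T-t)^{\alpha}f(|x|(T-t)^{\beta})$ with bounded and integrable
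profile. Its exponents are not fixed by dimensional analysis, but they are
unique, and so is $f$ up to scaling. Every solution with bounded and integrable
data converges to a member of this family, uniformly in relative error.
No symmetry or pointwise decay of the data is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to describe how the nonnegative solutions of
\begin{equation}\label{eq}
\partial_tu+(-\Delta)^s(u^m)=0,\qquad x\in\ren,\ t>0,
\end{equation}
disappear when diffusion is very fast. Throughout, $0<s<1$, $N>2s$, and
$(-\Delta)^s$ is the Fourier multiplier with symbol $|\xi|^{2s}$. If
$m<m_c=(N-2s)/N$, mass is lost at infinity, and a solution with data
\begin{equation}\label{data}
u_0\in L^1(\ren)\cap L^\infty(\ren),\qquad u_0\ge0,\quad u_0\not\equiv0,
\end{equation}
vanishes identically at a finite time $T$, \cite{PQRV}. Its shape just before
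$T$ was found by Jin and Xiong \cite{JX} for one value of $m$, the conformal
exponent $m_s=(N-2s)/(N+2s)$. We treat the whole interval
\begin{equation}\label{range}
m_s<m<m_c .
\end{equation}

The natural candidates for the final shape are self-similar. The equation gives
one relation between the two similarity exponents, and there is no conservation
law to give a second one. So we face a nonlinear eigenvalue problem for a
nonlocal operator. Our first theorem solves it.

\begin{thm}\label{thm1}
Assume \eqref{range}. There are $\beta>0$ and a positive continuous function
$f$ on $[0,\infty)$ such that, with $\alpha=(1+2s\beta)/(1-m)$,
\begin{equation}\label{sss}
u^*_\lambda(x,t)=\lambda^{2s/(1-m)}(T-t)^{\alpha}
f\big(\lambda|x|(T-t)^{\beta}\big)
\end{equation}
solves \eqref{eq} for all $\lambda,T>0$. The profile $f$ is nonincreasing, and
$r^{(N-2s)/m}f(r)$ is nondecreasing and bounded. The exponent satisfies
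\begin{equation}\label{betab}
\frac{2s-\kappa}{2\kappa+4sm}\le\beta\le\frac1\kappa,
\qquad\text{where }\ \kappa=\frac{N-2s}{m}-N .
\end{equation}
Any solution with data \eqref{data} and extinction time $T$ that has the form
$(T-t)^{\alpha'}g(x(T-t)^{\beta'})$, radial or not, is one of the $u^*_\lambda$.
\end{thm}

The second theorem says that no other extinction behaviour occurs.

\begin{thm}\label{thm2}
Assume \eqref{range}, and let $u$ be the solution of \eqref{eq}--\eqref{data},
with extinction time $T$. There is $\lambda>0$ such that
$$
\lim_{t\to T}\ \sup_{x\in\ren}
\left|\frac{u(x,t)}{u^*_\lambda(x,t)}-1\right|=0 .
$$
\end{thm}

The plan comes from V\'azquez's construction of the Barenblatt solutions for
$m>m_c$, \cite{V}: pass to the Riesz potential of $u$, prove a uniqueness
theorem there by comparison, and let the scaling group turn uniqueness into
self-similarity. Here plain comparison is of little use, since strictly ordered
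solutions vanish at different times. We compare the \emph{steepness} of
potentials instead, by a maximum principle that involves two points at once.

Sections \ref{s.spec} and \ref{s.bounds} produce one radial solution whose shape
stays under control until extinction. In Sections \ref{s.spread} to \ref{s.uniq}
we show that every solution is asymptotic to a rescaling of it. Both theorems
follow in Section \ref{s.self}. A reflection principle for spheres, which
handles the lack of symmetry, is proved in Section \ref{s.alek}. An appendix and
some comments complete the paper.

\section{Motivation and earlier work}

For $s=1$ the self-similar solutions with anomalous exponents were found by King
\cite{K}. Peletier and Zhang \cite{PZ} proved their existence and uniqueness by
phase-plane analysis. Galaktionov and Peletier \cite{GP} showed that they attract
radial solutions, and del Pino and S\'aez \cite{PS} treated nonradial data at the
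conformal exponent. An account is given in \cite[Chapter 7]{V06}. Data with
nonintegrable tails can lead to other profiles, \cite{BBDGV,DS}.

\head{The fractional equation.}
The basic theory is due to de Pablo, Quir\'os, Rodr\'iguez and V\'azquez
\cite{PQRV,VPQR}. Estimates for the extinction time are in \cite{BV,VV}. The
theorem of \cite{JX} rests on conformal invariance: at $m=m_s$ one has $\beta=0$
and an explicit profile. For other exponents there is neither this invariance nor
a phase plane. To our knowledge the existence of a solution like \eqref{sss} was
open, as was the extinction behaviour of radial solutions.

\head{Sources of the method.}
The use of potentials for uniqueness is due to Pierre \cite{Pi}, and to \cite{V}
in the fractional case. Ordering by steepness is familiar from the theory of
travelling fronts, see \cite{DGM}. Our barriers, with a decaying error and a
drifting parameter, are modelled on those of Fife and McLeod \cite{FM} and Chen
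\cite{Ch}. Conformal reflections were applied to the Yamabe flow by Ye \cite{Ye}
and to its fractional version in \cite{JX}; see \cite{Li,CLZ} for nonlocal
elliptic problems. The energy argument of Section \ref{s.spread} is in the
spirit of Berryman and Holland \cite{BH}.

\section{Preliminaries}

\head{Notation.} We assume \eqref{range} from now on, and put
$$
n=N-2s,\qquad \gamma=\frac nm=N+\kappa,\qquad q=\frac{2sm}{1-m}.
$$
Then $0<\kappa<2s$, $n/2<q<n$, $(1-m)\gamma=2s+\kappa$ and $q/m=q+2s$. We write
$L=(-\Delta)^s$ and $D=x\cdot\nabla$, and $I=L^{-1}$ is convolution with a
multiple of $|x|^{-n}$. Radial functions are also regarded as functions of
$r=|x|$. Constants $c,C>0$ may depend on $N,s,m$ and on the solution under
study, and $A\asymp B$ means $cB\le A\le CB$.

\head{Basic theory.} We use the following facts from \cite{PQRV}. Problem
\eqref{eq}--\eqref{data} has a unique weak solution $u\in C([0,\infty);L^1)$,
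with $w=u^m\in L^2_{loc}((0,\infty);\dot H^s)$. It is the limit of the implicit
Euler scheme. The steps of the scheme and the flow are order-preserving
contractions in $L^1$. The $L^p$ norms do not increase, and
$\frac d{dt}\int u^{1+m}=-(1+m)\|w\|_{\dot H^s}^2$. The solution is positive and
locally H\"older continuous for $0<t<T$, it is zero for $t\ge T$, and
$t^{-1/(1-m)}u$ is nonincreasing in $t$.

Positive solutions are classical, \cite{VPQR}. The spatial Schauder estimates of
\cite{MP} apply to $w_t+aLw=0$, $a=mw^{1-1/m}$, after a cutoff, and can be
iterated. Hence all $x$-derivatives of $w$ and $w_t$ are continuous for $0<t<T$.
In a cylinder they are bounded in terms of $\sup_t\int w\,(1+|x|)^{-N-2s}dx$ and
of bounds for $|\log w|$ and $|\nabla w|$ in a larger cylinder. This is needed
only in Sections \ref{s.spec} and \ref{s.bounds}.

\head{Potential equation and scaling.} As in \cite{V}, $U=Iu$ satisfies
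\begin{equation}\label{PE}
U_t=-w=-(LU)^m,\qquad U(x,t)=\int_t^Tw(x,t')\,dt' .
\end{equation}
This equation is invariant under
$U\mapsto b\,U(\lambda x,b^{m-1}\lambda^{2sm}t)$ for $b,\lambda>0$. The
monotonicity of $t^{-1/(1-m)}u$ gives
\begin{equation}\label{BC}
w(t)\le\frac{C\,U(t_1)}{t-t_1}\quad(0\le t_1<t),\qquad
U(t)\le C(T-t)\,w(t)\quad(T/2\le t<T).
\end{equation}
Since $0<q<n$, a multiple of $(T'-t)^{1/(1-m)}|x|^{-q}$ solves \eqref{PE} for
$x\ne0$. Comparison with it yields
\begin{equation}\label{life}
T-t\le C\Big(\sup_x|x|^qU(x,t)\Big)^{1-m}.
\end{equation}

The next two results are proved in the Appendix and in Section \ref{s.alek},
independently of Sections \ref{s.spec} to \ref{s.self}.

\begin{prop}\label{p.tail}
For each $t_1>0$ there is $C$ such that $U\le C(1+|x|)^{-n}$ and
$u\le C(1+|x|)^{-\gamma}$ for $t\ge t_1$. In particular $|x|^nU(x,t)$ tends to a
fixed multiple of $\int u(t)$ as $|x|\to\infty$.
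\end{prop}

\begin{prop}\label{p.sym}
There is $C_*$ such that, for $T/2\le t<T$ and all $x,z\in\ren$,
\begin{equation}\label{sym}
U(x,t)\le\Big(1+\frac{C_*}{1+|x|}\Big)
\max\Big\{1,\frac{1+|z|}{1+|x|}\Big\}^n\,U(z,t).
\end{equation}
\end{prop}

\head{The radial kernel.} For radial $g$ we have
$Lg(r)={\rm p.v.}\int_0^\infty(g(r)-g(\rho))J(r,\rho)\,d\rho$, where
$$
J(r,\rho)=\frac{\rho^{N-1}\,j(|\log(\rho/r)|)}{\max\{r,\rho\}^{N+2s}},\qquad
j(h)=c_{N,s}\int_{\mathbb S^{N-1}}\frac{d\omega}{|e_1-e^{-h}\omega|^{N+2s}} .
$$
The function $j$ is a multiple of ${}_2F_1(\frac N2+s,1+s;\frac N2;e^{-2h})$.
Thus $j'<0$, $j\asymp1+h^{-1-2s}$, and $-j'\asymp h^{-2-2s}$ for $h\le1$.

Call a radial function $g>0$ \emph{admissible} if $g$ is nonincreasing and
$r^\gamma g$ is nondecreasing. Let $r_1$ lie strictly between $\rho$ and $r_2$.
For admissible $g$ the formula for $J$ gives
\begin{equation}\label{near}
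\frac{J(r_1,\rho)/g(r_1)}{J(r_2,\rho)/g(r_2)}\ \ge\
\frac{j(|\log(\rho/r_1)|)}{j(|\log(\rho/r_2)|)}\times
\begin{cases}(r_2/r_1)^{2s-\kappa}&\text{if }r_1<r_2,\\
g(r_2)/g(r_1)&\text{if }r_1>r_2.\end{cases}
\end{equation}
The right side exceeds $1$: the point nearer to $\rho$ has the larger weighted
kernel. This fact replaces the counting of intersections.

\section{A special radial solution}\label{s.spec}

Let $\phi$ be the solution with datum $(1+r^2)^{-\gamma/2}$ and let $T_0$ be its
extinction time. Put $W=\phi^m$ and $\Phi=I\phi$. We write these as functions of
$r$ and of the remaining time $S=T_0-t$, so that $\Phi_S=W$. Define
$$
\sigma=\frac\Phi W,\qquad K=-\frac{D\Phi}\Phi,\qquad
h_\theta=\frac{\theta\Phi+D\Phi}{W}=(\theta-K)\sigma,
$$
and the numbers $a=s-\kappa/2\in(0,1)$, $\theta_-=n+\kappa$,
$\theta_+=\theta_-/a$.

\begin{prop}\label{p.mono}
The function $\phi$ is admissible at each time $t<T_0$ and nonincreasing in $t$.
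Moreover, $h_{\theta_-}$ is nonincreasing in $r$ and $h_{\theta_+}$ is
nondecreasing in $r$.
\end{prop}

\pf (i) {\sl Admissibility.} Consider one Euler step $v+\tau L(v^m)=g$, where
$g\le(1+r^2)^{-\gamma/2}$ is admissible and H\"older continuous, and
$0\le L(g^m)\in L^1\cap L^\infty$. The datum has these properties, since
$L(1+r^2)^{-n/2}=c(1+r^2)^{-(N+2s)/2}$. By comparison $v\le g$. So
$L(v^m)\ge0$, and $v^m=I(g-v)/\tau$ is positive and H\"older continuous. The
function $v$ is radial and nonincreasing by the elliptic reflection principle of
\cite{V}. The bounded function $z(\xi)=|\xi|^{-n}v^m(1/|\xi|)$ solves
$$
z^{1/m}+\tau|\xi|^{2s-\kappa}Lz=|\xi|^{-\gamma}g(1/|\xi|),\qquad Lz\ge0
\qquad(\xi\neq0),
$$
and the right side is nonincreasing in $|\xi|$.

Take a closed half-space that does not contain $0$, with reflection
$\xi\mapsto\xi'$. Put $z_\ve=z+\ve|\xi|^{-n}$. If $z_\ve(\xi)-z_\ve(\xi')$ is
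positive somewhere in the half-space, it has a positive maximum there. At that
point $z(\xi)>z(\xi')$, $Lz(\xi)>Lz(\xi')\ge0$ and $|\xi|>|\xi'|$, which
contradicts the equation. Letting $\ve\to0$ we see that $z$ is nonincreasing, so
$v$ is admissible. The first assertion follows by induction and passage to the
limit. By \eqref{PE} it implies $0\le K\le n$ and $\sigma\le S$.

\smallskip
(ii) {\sl The initial time.} The hypergeometric formula for the Riesz potential
of $(1+r^2)^{-\gamma/2}$, \cite{DKK}, reads
$\Phi=c\,{}_2F_1(\frac n2,\frac\gamma2-s;\frac N2;-r^2)$. With
$\xi=r^2/(1+r^2)$, Pfaff's transformation gives
$$
\sigma=c\,{}_2F_1\big(\tfrac n2,a;\tfrac N2;\xi\big)=\sum_{i\ge0}c_i\xi^i,\qquad
h_\theta=(\theta-n\xi)\sigma+2\xi(1-\xi)\sigma_\xi .
$$
The coefficient of $\xi^{i+1}$ in $h_\theta$ is $(\theta+2i+2)c_{i+1}-(n+2i)c_i$.
It has the sign of $\theta(i+a)-\theta_-(i+1)$, which is negative for
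$\theta=\theta_-$ and nonnegative for $\theta=\theta_+$.

\smallskip
(iii) {\sl Propagation.} Introduce the operator
$$
\cA h=\frac m\phi\big(h\,LW-L(Wh)\big)
=m\ {\rm p.v.}\!\int_0^\infty(h(\rho)-h(r))\,W(\rho)\,
\frac{J(r,\rho)}{\phi(r)}\,d\rho .
$$
For any $\psi$ we have $(\partial_t-\cA)(\psi/W)=\psi_t/W+mL\psi/\phi$. Since
$LD\Phi=D\phi+2s\phi$,
\begin{equation}\label{lin}
(\partial_t-\cA)h_\theta=-(1-m)(\theta-q),\qquad(\partial_t-\cA)(1/W)=0 .
\end{equation}
Let $h$ be $h_{\theta_-}$ or $-h_{\theta_+}$. It is bounded. It is continuous up
to $t=0$, because $|LD\Phi|\le C\phi$ makes $D\Phi$ equicontinuous. Put
$h^\pm=h\pm\ve/W$ and fix $t_1<T_0$.

Suppose that $h^-(r')-h^+(r)-\ve t$ is positive somewhere in
$\{r\le r',\ t\le t_1\}$. Since $1/W\to\infty$ at infinity, it has a maximum, and
there $t>0$ and $r<r'$. At that time put $P=W(h^+-h^+(r))$ and
$Q=W(h^--h^-(r'))$. Then $P\ge0$ on $[0,r']$, $Q\le0$ on $[r,\infty)$, and
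$P\ge Q$ everywhere. By \eqref{near},
$$
P(\rho)\,\frac{J(r,\rho)}{\phi(r)}\ \ge\ Q(\rho)\,\frac{J(r',\rho)}{\phi(r')}
$$
on each of the intervals $(0,r)$, $(r,r')$, $(r',\infty)$. Hence
$\cA h^+(r)\ge\cA h^-(r')$. By \eqref{lin} the time derivative at the maximum is
at most $-\ve$, which is impossible. Now let $\ve\to0$. \qed

Since $h_\theta=h_q+(\theta-q)\sigma$ and $\theta_--K\ge\kappa$, the proposition
gives
\begin{equation}\label{pinch}
0\le(\theta_--q)D\sigma\le-Dh_q\le(\theta_+-q)D\sigma,\qquad
DK\ge\kappa\,D\sigma/\sigma .
\end{equation}
At $r=0$ we have $h_\theta=\theta\sigma$ and
$\cA h_{\theta_-}\le0\le\cA h_{\theta_+}$. Integrating \eqref{lin} up to $T_0$,
\begin{equation}\label{sig0}
(1-m)(1-q/\theta_-)\le\sigma(0,S)/S\le(1-m)(1-q/\theta_+).
\end{equation}
Thus $cS\le\sigma\le S$. Define the length scale $R(S)$ by
$\Phi(0,S)=S^{1/(1-m)}R(S)^{-q}$, and put $\beta_-=1/((1-m)(\theta_+-q))$. We
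have obtained
\begin{equation}\label{rates}
1\le\frac{S\,\Phi_S}{\Phi}\le C,\qquad
\beta_-\le-\frac{S\,R'(S)}{R(S)}\le\frac1\kappa .
\end{equation}

\section{Uniform bounds for the special solution}\label{s.bounds}

The normalized profiles are
$$
F_S(r)=\frac{\Phi(R(S)r,S)}{\Phi(0,S)},\qquad f_S=LF_S,\qquad
\hat\sigma_S(r)=\frac{F_S}{f_S^m}=\frac{\sigma(R(S)r,S)}S .
$$
We must rule out that they follow the singular solution $r^{-q}$ over longer and
longer ranges of $r$.

\begin{prop}\label{p.unif}
The following hold uniformly for $0<S\le T_0/2$.

{\rm(a)} $F_S\asymp f_S^m\asymp(1+r)^{-n}$.

{\rm(b)} $D\hat\sigma_S\ge c(A)>0$ on $[1/A,A]$, for every $A>1$.

{\rm(c)} $(1+r)^nF_S$ and $\hat\sigma_S$ are equicontinuous on the compact
interval $[0,\infty]$.
\end{prop}

\pf (i) Let $Z=r^q\Phi/S^{1/(1-m)}$. As $\phi$ is nonincreasing,
$\Phi\ge cr^{2s}\phi\ge cr^{2s}(\Phi/S)^{1/m}$, whence $Z\le C$. On the other hand,
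\begin{equation}\label{boot}
\Phi\le C\,I\big((\Phi/S)^{1/m}\big).
\end{equation}
This gives $\sup_rZ\le C(\sup_rZ)^{1/m}$, so $\sup_rZ\ge z_0>0$.

\smallskip
(ii) Let $H$ be smooth for $r>0$ and nonincreasing, with $DH(r_0)=0$, $r_0>0$.
Then $H-H(r_0)$ vanishes to third order at $r_0$, and we may differentiate under
the integral:
\begin{equation}\label{DA}
\partial_r\cA H(r_0)=m\int_0^\infty(H(\rho)-H(r_0))\,W(\rho)\,
\partial_r\Big[\frac{J(r,\rho)}{\phi(r)}\Big]_{r=r_0}d\rho .
\end{equation}
By admissibility the last factor has the sign of $\rho-r_0$, and its modulus is
at least that of the term containing $j'$. So the integrand is $\le0$, and it is
negative wherever $H(\rho)\ne H(r_0)$.

Apply this to $h=h_q$, which solves $h_t=\cA h$. It is not constant, because
$q-K$ changes sign. A zero of $Dh$ with $r,t>0$ would be a maximum of $Dh$ with
$\partial_tDh<0$. Therefore $Dh<0$ for $r,t>0$.

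\smallskip
(iii) Fix $z\in(0,z_0)$ and a smooth $\Psi$ with values in $[0,1]$, equal to $0$
on $[0,z/2]$ and to $1$ on $[z,\infty)$. We claim that for some $\ve>0$
\begin{equation}\label{slope}
Dh+\ve S\,\Psi(Z)<0\qquad\text{for }r>0,\ S\le T_0/2 .
\end{equation}
Suppose not. The set $\{Z\ge z/2\}$ is compact as long as $S$ stays away from $0$.
So for each small $\ve$ equality is reached at a first time, at a point where
$Z\ge z/2$, and the corresponding $S$ tends to $0$ with $\ve$. Use the scaling
group to move this point to $r=S=1$.

The rescaled solutions satisfy $W\le Cr^{-q}$, $W(1,S)\ge c$ and $|DW|\le nW$ for
$1/2\le S\le2$. By the Schauder estimates, $W(\cdot,1)$ and $\Phi(\cdot,1)$
converge smoothly on compact subsets of $\{r>0\}$ along a sequence $\ve\to0$.
Let $\Theta(r)=\int_1^r\Psi(Z)\,d\rho/\rho$ and $H=h+\ve\Theta$, at $S=1$. Then
$H$ is nonincreasing, $DH(1)=0$, and at $r=S=1$
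$$
0\le\partial_t\big(Dh+\ve S\Psi(Z)\big)=D\cA H+\ve E,\qquad
E=-\Psi(Z)+\Psi'(Z)Z_t-D\cA\Theta .
$$
The numbers $E$ are bounded, by \eqref{rates}, the smooth convergence and the
bound $W|\Theta|\le Cr^{-q}|\log r|$. Since $D\cA H\le0$, we get $E\ge0$ and
$D\cA H(1)\to0$.

By \eqref{DA} the limit of $h$ is constant. By \eqref{pinch} the limit of
$\sigma$ is constant, hence also that of $K$. So the limit of $Z$ is a bounded
power of $r$, that is, a constant. This constant is at least $z_0$, because
\eqref{boot} passes to the limit. In the limit, therefore, $\Psi(Z)=1$,
$\Psi'(Z)=0$, $\Theta=\log r$ and $W=cr^{-q}$, and $\cA\Theta$ is constant by
homogeneity. Thus $E\to-1$, a contradiction.

\smallskip
(iv) Let $R_1$ be a maximum point of $Z(\cdot,S)$. Note that $D\log Z=q-K$ is
bounded and nonincreasing. By \eqref{slope} with $z=z_0/2$ and \eqref{pinch},
$DK\ge c$ for $|\log(r/R_1)|\le c$. Hence
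$Z\le C\min\{(r/R_1)^{e},(R_1/r)^{e'}\}$ with $e,e'>0$.

Insertion in \eqref{boot} replaces $e$ by $\min\{e/m,q\}$ and $e'$ by
$\min\{e'/m,n-q\}$, provided we lower the initial exponents slightly to avoid
equality in these minima. After finitely many steps
$$
\Phi\le C\,S^{1/(1-m)}R_1^{-q}(1+r/R_1)^{-n}.
$$
The reverse inequality follows from $Z(R_1)\ge z_0$ and $0\le K\le n$. So
$R_1\asymp R$, and (a) holds. Now (b) follows from \eqref{slope} with $z$ small
and \eqref{pinch}.

The first part of (c) follows from $F_S=If_S$ and (a). For the second, we have
$|D\log\sigma|\le n$, and
$1\le\sigma(r')/\sigma(r)\le(\theta_--K(r))/(\theta_--K(r'))$ for $r\le r'$.
Since $K$ is monotone, (a) shows that $K(R(S)r)$ tends to $0$ as $r\to0$ and to
$n$ as $r\to\infty$, uniformly in $S$. \qed

\section{Spreading of general solutions}\label{s.spread}

Let $u$ be any solution with data \eqref{data}. We have
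$\min_{B_r}U\ge cr^{2s}\min_{B_r}u$. Together with \eqref{BC} and \eqref{sym}
this gives
\begin{equation}\label{morrey}
U(x,t)\le C(T-t)^{1/(1-m)}(1+|x|)^{-q},\qquad T/2\le t<T .
\end{equation}

\begin{prop}\label{p.flat}
There are times $t_i\to T$ such that $U(\cdot,t_i)/\|U(t_i)\|_\infty\to1$
locally uniformly.
\end{prop}

\pf It suffices to find $t_i\to T$ with
$\|u(t_i)\|_\infty/\|U(t_i)\|_\infty\to0$. Indeed, the interpolation inequality
$[U]_{C^s}^2\le C\|U\|_\infty\|LU\|_\infty$ then shows that every limit of the
normalized potentials is constant. The constant is $1$ by \eqref{sym} with $z=0$.

Suppose instead that $\|U\|_\infty\le C\|u\|_\infty$ for all $t$ near $T$. By
\eqref{BC}, $\|U(t+\tau)\|_\infty\le C(\|U(t)\|_\infty/\tau)^{1/m}$. So the norm
is halved within a time $C\|U(t)\|_\infty^{1-m}$. Summing,
$T-t\le C\|U(t)\|_\infty^{1-m}$.

Put $V=(T-t)^{-1/(1-m)}U$, $v=LV$ and $\tau=-\log(T-t)$. By \eqref{sym},
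\eqref{morrey} and \eqref{BC}, for large $\tau$ we have $V(0)\ge c$ and
$V+v^m\le C(1+|x|)^{-q}$. Moreover $V_\tau=V/(1-m)-v^m$, and
$$
\frac d{d\tau}\int\Big(\frac{v^{1+m}}{1+m}-\frac{vV}{2(1-m)}\Big)dx
=-\|V_\tau\|^2_{\dot H^s}.
$$
The integral is bounded because $2q+2s>N$. By Sobolev's inequality, $V_\tau\to0$
a.e.\ along a sequence of times. Along a subsequence $V$ converges to a bounded
positive solution of $V=c\,I(V^{1/m})$. But this equation has no locally bounded
positive solution when $N/n\le1/m<(N+2s)/n$, \cite{Li}. \qed

\section{A two-point comparison principle}\label{s.two}

\head{The barriers.} Put $\mu=sm$, $\epsilon_1=\mu/(4n+6)$,
$\epsilon=\epsilon_1\beta_-$, and
$$
\Xi=I\big(r^{-\mu-2s}(1+r)^{\mu-n-\kappa/2}\big).
$$
Then $\Xi\asymp r^{-\mu}(1+r)^{\mu-n}$ and $-\theta_-\Xi\le D\Xi\le0$.

The barriers depend on a sign $\iota=\pm1$ and on positive numbers $b$, $M$,
$\delta_0$ and $S_0\le T_0/2$. We always require
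\begin{equation}\label{adm}
R(S_0)^{-\epsilon_1}\le\delta_0\le\delta_*,
\end{equation}
where $\delta_*$ and $M\delta_*$ are small. For $0<S\le S_0$ put
$\delta=\delta_0(S/S_0)^\epsilon$. By \eqref{rates}, $\delta\ge R^{-\epsilon_1}$,
where $R=R(S)$. Define
$$
\Phi^-(x,S)=b\,e^{\iota M\delta}\,\Phi(x,S),\qquad
\Phi^+(x,S)=\Phi^-(x,S)+\delta\,\Phi^-(0,S)\,\Xi(x/R).
$$
The relative gap $d=\Phi^+/\Phi^--1$ satisfies
\begin{equation}\label{gap}
d(x)\asymp\delta\big(1+(R/|x|)^\mu\big),\qquad
\frac{C_*}{1+|x|}\le\frac{d(x)}4 ,
\end{equation}
the second because $\delta R^\mu\ge1/\delta$ is large. By \eqref{rates} and the
bounds on $D\Xi$,
\begin{equation}\label{speed}
\Phi^-_S=b\,e^{\iota M\delta}\,W\,(1+\iota M\epsilon\delta\,\sigma/S)>0,\qquad
\Phi^-_S\le\Phi^+_S\le(1+C_0d)\,\Phi^-_S .
\end{equation}

\head{Crossings.} A bar denotes the mean over spheres centred at $0$. A
\emph{crossing} is a quadruple $(r,x,S,t)$ with $S\le S_0$, $T/2\le t<T$ and
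$$
\iota\,(r-|x|)\ge0,\qquad\bar U(r,t)\le\Phi^-(r,S),\qquad U(x,t)\ge\Phi^+(x,S).
$$
It is \emph{strict} if the last two inequalities are strict. The absence of
crossings says that $U$ is almost steeper than $b\Phi$ if $\iota=-1$, and almost
flatter if $\iota=1$. At any crossing, \eqref{sym} and \eqref{gap} give
\begin{equation}\label{static}
\max\{1,r/|x|\}^n\,\Phi(r,S)\ge(1+c\delta)\,\Phi(x,S).
\end{equation}
In particular $r\ne|x|$. Also
\begin{equation}\label{out}
\max\{r,|x|\}\ge\delta^{-4}.
\end{equation}
Otherwise \eqref{sym} would give $U(x)\le C\delta^{-4n}\Phi^-(0)$, whereas
$\Phi^+(x)\ge c\delta(\delta^4R)^\mu\Phi^-(0)\ge c\delta^{-4n-1}\Phi^-(0)$.

\begin{thm}\label{t.two}
There are $M$ and $\delta_*$, depending only on $u,N,s,m$, with the following
property. Assume \eqref{adm} and let $T/2\le t_0<T$. Suppose that there is no
crossing with $t=t_0$, and none with $S=S_0$ and $t\ge t_0$. Then there is no
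strict crossing with $t\ge t_0$.
\end{thm}

\pf The constants below do not depend on $M$. We choose $M$ in step (v), and
$\delta_*$ last.

\smallskip
(i) {\sl First contact.} A strict crossing satisfies, for some $\nu>0$,
\begin{equation}\label{nu}
\bar U(r,t)+\nu\le\Phi^-(r,S),\qquad U(x,t)-\nu\ge\Phi^+(x,S).
\end{equation}
The crossings with $t\ge t_0$ that satisfy \eqref{nu} form a compact set, on
which $S>0$, $x\ne0$ and $t<T$. Take one with the least $t$. Then $t>t_0$ and
$S<S_0$.

At this time no member of the set has a strict inequality in \eqref{nu}. If it
had, a small change of $S$ would make both strict, and $t$ could be decreased.
Furthermore
\begin{equation}\label{contact}
\frac{w(x,t)}{\Phi^+_S(x,S)}\le\frac{\bar w(r,t)}{\Phi^-_S(r,S)} .
\end{equation}
If not, take $v$ between the two quotients. Then \eqref{nu} holds at
$(S+v\tau,t-\tau)$ for small $\tau>0$.

\smallskip
(ii) {\sl Normalization.} Freeze $t$ and $S$. Divide lengths by $R$ and
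potentials by $\Phi^-(0,S)$, keeping the same letters, and drop the index from
$F_S,f_S,\hat\sigma_S$. Put $r'=|x|$, $d=d(x)$, and
$$
P=\bar U+\nu-F,\quad Q=U-\nu-F-\delta\Xi,\quad
X=\frac{LP(r)}{f(r)},\quad Y=\frac{LQ(x)}{f(r')} .
$$
Then $\bar u(r)=(1+X)f(r)$ and $u(x)=(1+Y+\delta\Upsilon)f(r')$, where
$\Upsilon=L\Xi(r')/f(r')$. Define $\eta\ge c\delta$ by $1+\eta=(1+C_0d)^{1/m}$.
Since $\bar w\le\bar u^m$ and $\hat\sigma$ is nondecreasing, \eqref{contact} and
\eqref{speed} give
\begin{equation}\label{upper}
1+Y+\delta\Upsilon\le(1+\eta)(1+X)
\big(1-cM\delta\,|\hat\sigma(r)-\hat\sigma(r')|\big).
\end{equation}
We shall contradict this by bounding $Y$ from below.

\smallskip
(iii) {\sl Signs.} The radii $r,r'$ cut $(0,\infty)$ into a middle interval, a
\emph{low side} adjacent to $r$, and a \emph{high side} adjacent to $r'$. Let
$\tilde Q(\rho)$ and $\tilde U(\rho)$ be the means over $\{|z|=\rho\}$ with
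weight $|x-z|^{-N-2s}$. By (i), $P(r)=Q(x)=0$, $P\ge0$ off the high side, and
$\tilde Q\le0$ off the low side. With $J_1=J(r,\cdot)/f(r)$ and
$J_2=J(r',\cdot)/f(r')$,
$$
Y-\omega X=\int_0^\infty(\omega PJ_1-\tilde QJ_2)\,d\rho
\qquad\text{for every }\omega .
$$

We have $\tilde U\le(1+\ve)\bar U$, with
$$
\ve(\rho)=\min\big\{C_*(1+R\rho)^{-1},\ C(1+Rr')^{-1/2}\big\}.
$$
The first bound is \eqref{sym}. It implies the second unless $Rr'\ge1$ and
$2R\rho\le(Rr')^{1/2}$. In that case the weight is constant on the sphere up to a
factor $1+C\rho/r'$, which gives the second bound. By \eqref{out},
$\ve\le C\delta^2$ on the low side. By \eqref{gap}, $\ve F\le\delta\Xi/4$, and so
\begin{equation}\label{PQ}
\tilde Q\le(1+\ve)P-\tfrac12\delta\,\Xi .
\end{equation}

Let $\omega\ge1/2$ be such that
\begin{equation}\label{om}
\omega J_1\ge(1+C\delta^2)J_2\qquad\text{on the low side}.
\end{equation}
Then the integrand is nonnegative on the low side and in the middle. On the high
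side $J_2\ge J_1$ and $\tilde Q\le0$. There \eqref{PQ} shows that the integrand
is at least $c\delta\Xi J_1$ if $P\ge0$, and at least
$\frac12\delta\Xi J_1+|P|(J_2-\omega J_1)$ if $P<0$. Thus
\begin{equation}\label{lower}
Y-\omega X\ge\int_{\rm high}
\big(c\,\delta\,\Xi J_1-P_-\,(\omega J_1-J_2)_+\big)\,d\rho,\qquad0\le P_-\le F .
\end{equation}

\smallskip
(iv) {\sl The gain.} Take $\omega=1+\eta$, which satisfies \eqref{om} by
\eqref{near}. Let $\ell_0=|\log(r/r')|\in(0,\infty]$ and
$\ell=\min\{1,\ell_0\}$. Use $h=|\log(\rho/r')|$ as the variable on the high
side. Then $FJ_1\,d\rho=p(h)\,j(h+\ell_0)\,dh$, where $-N\le p'/p\le-2s$ because
$0\le K\le n$. Therefore, for $H\ge1$,
$$
\Lambda:=\int_{h<\ell}FJ_1\,d\rho\ge c\,p(0)\,\ell^{-2s},\qquad
\int_{h>H\ell}FJ_1\,d\rho\le CH^{-2s}\Lambda .
$$
The positive term in \eqref{lower} is at least $c\,d\Lambda$. We claim that
\begin{equation}\label{gain}
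Y\ge(1+\eta)X+c\,d\,\Lambda .
\end{equation}

By \eqref{near} and the bounds on $j$ and $j'$, there is $\eta_H\in(0,1)$ such
that $J_2\ge(1+\eta_H)J_1$ for $h\le H\ell$. If $\eta\le\eta_H$, the negative
term in \eqref{lower} lives on $\{h>H\ell\}$. It is then at most
$C\eta H^{-2s}\Lambda\le CdH^{-2s}\Lambda$, and \eqref{gain} follows once $H$ is
fixed large enough.

If $\eta>\eta_H$, then $d\ge c$, and \eqref{gap} shows that $r'\to0$ as
$\delta_*\to0$. So for $\rho\le r'$ we have, by \eqref{sym} and Proposition
\ref{p.unif}(c),
$$
\bar U(\rho)\ge\frac{1+d}{1+d/4}\,F(r')>1\ge F(\rho).
$$
Thus $P>0$ on $[0,r']$. This forces $r>r'$, so the high side is $(0,r')$ and the
negative term vanishes. Again \eqref{gain} holds.

\smallskip
(v) {\sl Conclusion.} Combining \eqref{upper} and \eqref{gain},
$$
c\,d\Lambda+\delta\Upsilon+cM\delta\,|\hat\sigma(r)-\hat\sigma(r')|\,(1+X)
\ \le\ \eta\ \le\ C\delta\,(1+r'^{-s}).
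$$
All three terms on the left are nonnegative. We have
$\Upsilon\ge c(r'^{-2s}+r'^{\kappa/2})$, so the second term gives $r'\asymp1$,
and then $\eta\le C\delta$. The first term now gives $\ell\ge c$. By Proposition
\ref{p.unif}(b), $|\hat\sigma(r)-\hat\sigma(r')|\ge c$. So the third term gives
$1+X\le C/M$, and we fix $M$ so that $X\le-1/2$.

Recall that $f^m=F/\hat\sigma$. With the bounds just found, the last factor in
\eqref{near} shows that $J_1\ge(1+c)J_2$ on the low side. Hence \eqref{om} also
holds for a fixed $\omega=1-c'<1$. Then \eqref{lower} gives
$Y\ge(1-c')X\ge X+c'/2$. But \eqref{upper} gives $Y\le X+C\delta$. This is a
contradiction when $\delta_*$ is small. \qed

\section{Uniqueness of the extinction behaviour}\label{s.uniq}

\begin{thm}\label{t.uniq}
For every solution with data \eqref{data} there is $b>0$ such that
$$
\frac{U(x,T-S)}{b\,\Phi(x,b^{m-1}S)}\to1\qquad
\text{as }S\to0,\ \text{ uniformly in }x\in\ren .
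$$
\end{thm}

\pf In the first two steps $\delta_0=\delta_*$ and $R_0=R(S_0)$. By
\eqref{static} and Proposition \ref{p.unif}(c) there is $A_1$, independent of $b$
and $S_0$, such that a crossing with $S=S_0$ has $|x|\ge R_0/A_1$ if $\iota=-1$,
and $|x|\le A_1R_0$ if $\iota=1$. By \eqref{rates},
$\Phi^-(r,S)\le2(S/S_0)\,\Phi^-(r,S_0)$.

\smallskip
(i) {\sl Theorem \ref{t.two} applies with $\iota=-1$.} Take $t_0=T/2$, and define
$b$ by $b\,\Phi(0,S_0)R_0^n=A$. Then $\Phi^-(r,S_0)\asymp A(R_0+r)^{-n}$. Since
$U\le C|x|^{-n}$, we can fix $A$, independently of $S_0$, so that there is no
crossing with $S=S_0$. At a crossing with $t=t_0$,
$$
c(1+r)^{-n}\le\bar U(r)\le C(S/S_0)(R_0+r)^{-n}.
$$
Hence $S\ge cS_0$, $\delta\ge c$ and $1+r\ge cR_0$. As $r\le|x|$ and $r^n\Phi$ is
nondecreasing,
$$
r^n\bar U(r)\le|x|^n\Phi^-(x)\le(1-c)\,|x|^nU(x).
$$
This is impossible for small $S_0$, because $R_0\to\infty$ and $|x|^nU(x,t_0)$
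has a positive limit at infinity.

\smallskip
(ii) {\sl It also applies with $\iota=1$.} Fix $S_0$ satisfying \eqref{adm}, and
$A$ with $A\,\Phi(A_1R_0,S_0)>1$. Take $t_0=t_i$ from Proposition \ref{p.flat}
and $b=A\|U(t_i)\|_\infty$. There is then no crossing with $S=S_0$ and
$t\ge t_0$. Let $U_i=U(t_i)/\|U(t_i)\|_\infty$. By Proposition \ref{p.flat} and
\eqref{sym} there are $r_i\to\infty$ such that, at a crossing with $t=t_i$,
$$
c\,(1+\min\{r,r_i\})^n\le(1+r)^n\,\bar U_i(r)\le C\,S/S_0 .
$$
For large $i$ this gives $r\le C$ and $\delta\ge c$. As $r\ge|x|$ and $\Phi$ is
nonincreasing, $\bar U_i(r)\le(1-c)U_i(x)\le1-c$. This contradicts Proposition
\ref{p.flat} when $i$ is large.

\smallskip
(iii) {\sl Two-sided bounds.} For $t$ near $T$ define $S(t)$ by
$\int\phi(\cdot,S(t))=\int u(\cdot,t)$. Then $S(t)\to0$. For the barriers of (i)
with $S=cS(t)$ we have $U>\Phi^+$ near infinity, by \eqref{rates}. Hence
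$\bar U\ge\Phi^-$ everywhere. For those of (ii) with $S=CS(t)$ we have
$\bar U<\Phi^-$ near infinity. Hence $U\le\Phi^+$ everywhere. Using \eqref{sym},
$$
c\,\Phi(x,S(t))\le U(x,t)\le C\,\Phi(0,S(t))\,\Xi\big(x/R(S(t))\big).
$$
The lower bound and \eqref{morrey} give $S(t)\le C(T-t)$. The upper bound and
\eqref{life} give $T-t\le CS(t)$. Now use \eqref{BC} with $t-t_1=T-t$ to bound
$u$, and note that $I(\Xi^{1/m})\le C(1+r)^{-n}$. For $t$ near $T$ we obtain
\begin{equation}\label{GHP}
U(x,t)\asymp\Phi(x,T-t),\qquad u(x,t)\asymp\phi(x,T-t).
\end{equation}

\smallskip
(iv) {\sl Limit pairs.} For $k\to0$ consider the rescaled solutions
$$
U_k(y,S)=\frac{U(R(k)y,T-kS)}{\Phi(0,k)},\qquad
\Phi_k(y,S)=\frac{\Phi(R(k)y,kS)}{\Phi(0,k)} .
$$
Their densities $LU_k$ and $L\Phi_k$ are comparable to $(1+|y|)^{-\gamma}$,
locally uniformly in $S>0$. So along subsequences $(U_k,\Phi_k)$ converges
locally uniformly to a \emph{limit pair} $(\tilde U,\tilde\Phi)$.

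The $S$-derivatives are nondecreasing in $S$ up to a factor $1+o(1)$, so they
converge a.e. Hence the densities converge in $L^1$ for a.e.\ $S$. By the $L^1$
contraction they converge for all $S$, and their limits are solutions. It follows
that $U_k/\tilde U\to1$ and $\Phi_k/\tilde\Phi\to1$, uniformly in $y$ and locally
uniformly in $S$. The function $\tilde U$ is radial by \eqref{sym}. The density
$\tilde\phi=L\tilde\Phi$ is admissible, and $\tilde\Phi$ inherits \eqref{sig0},
\eqref{rates} and Proposition \ref{p.unif}(a),(c) for all $S>0$.

For $b>0$ define $\Sigma_b(r,S)$ by
$$
\tilde U(r,S)=b\,\tilde\Phi(r,\Sigma_b(r,S)).
$$
It is $C^1$ in $S$, comparable to $S$, and continuous in $r\in[0,\infty]$. Let
$\mathcal B$ be the set of $b$ for which $\Sigma_b$ is nonincreasing in $r$, for
all $S$ and all limit pairs. It is closed in $(0,\infty)$.

If Theorem \ref{t.two} applies with $\iota=-1$ and some $b$, then
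$b\in\mathcal B$. Indeed, $\Sigma_b(r)<\Sigma_b(r')$ with $0<r<r'$ would produce
strict crossings for small $k$. So $\mathcal B\neq\emptyset$ by (i). Next, for
$b\in\mathcal B$ and $\Sigma=\Sigma_b(0,1)\ge1$,
$$
c\le\lim_{r\to\infty}\frac{r^n\tilde U(r,1)}{\tilde U(0,1)}
\le\lim_{r\to\infty}\frac{r^n\tilde\Phi(r,\Sigma)}{\tilde\Phi(0,\Sigma)}
\le C\,\Sigma^{-n\beta_-}.
$$
Since $\Sigma\to\infty$ as $b\to0$, the set $\mathcal B$ has a least element
$b_*>0$. From now on $\Sigma=\Sigma_{b_*}$.

\smallskip
(v) {\sl For each $S$, $\Sigma$ is constant or strictly decreasing in $r$.}
Suppose $\Sigma(r,S)=\Sigma(r',S)=\Sigma_0$ with $r<r'$. The difference of the
two values has a minimum at this $S$, so their $S$-derivatives agree. Put
$P=\tilde U(\cdot,S)/b_*-\tilde\Phi(\cdot,\Sigma_0)$ and
$g=\tilde\phi(\cdot,\Sigma_0)$. At $r$ and $r'$ we have
\begin{equation}\label{clock}
\partial_S\Sigma=b_*^{m-1}(1+LP/g)^m .
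\end{equation}
Therefore $\int P(\rho)\,[J(r,\rho)/g(r)-J(r',\rho)/g(r')]\,d\rho=0$. But $P\ge0$
on $[0,r]$, $P=0$ on $[r,r']$, and $P\le0$ beyond. By \eqref{near}, $P\equiv0$.

\smallskip
(vi) {\sl Strict decrease is impossible.} Suppose it occurs for some limit pair
at $S=S_1$, and write $\Sigma(r)=\Sigma(r,S_1)$. For $k$ in the corresponding
sequence take
$$
\iota=-1,\qquad b=b_*e^{-\delta_0},\qquad S_0=2k\,\Sigma(0),\qquad t_0=T-kS_1 .
$$
If $\delta_0$ is small and then $k$ is small, \eqref{adm} holds and
$U(t_0)<\Phi^-(\cdot,S_0)$. So there is no crossing with $S=S_0$ and $t\ge t_0$.
Since $b\notin\mathcal B$, there must be a crossing with $t=t_0$. Its parameter
$S$ is comparable to $k$, by \eqref{GHP}.

Let $k\to0$ and write $\tilde\sigma=\tilde\Phi/\tilde\Phi_S$. We obtain
$0\le r\le r'\le\infty$, $S\asymp1$ and $\zeta\in[\delta_0,(1+M)\delta_0]$ with
$$
\int_{\Sigma(r)}^{S}\frac{dS'}{\tilde\sigma(r,S')}\ge\zeta,\qquad
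\int_{\Sigma(r')}^{S}\frac{dS'}{\tilde\sigma(r',S')}\le\zeta-c\,\delta_0 .
$$
Hence $\Sigma(r')\le\Sigma(r)\le S\le\Sigma(r')+C\delta_0$. Now let
$\delta_0\to0$. As $\Sigma$ is strictly decreasing, $r$ and $r'$ have a common
limit in $[0,\infty]$ along a subsequence. By Proposition \ref{p.unif}(c) the
second integral is at least $1-o(1)$ times the first. This contradicts the two
inequalities.

So $\Sigma$ does not depend on $r$. By \eqref{clock} with $P=0$, and since
$\Sigma\asymp S$, we get $\Sigma=b_*^{m-1}S$. This holds for every limit pair
with the same $b_*$, which proves the theorem. \qed

\section{Self-similarity. Proof of the main theorems}\label{s.self}

\noindent$\bullet$ {\sl Existence.} For $\lambda>0$, the function
$\Phi(\lambda x,\lambda^{2sm}S)$ is the potential of a solution with data
\eqref{data}. Apply Theorem \ref{t.uniq} to it, and pass to a fixed limit
$\tilde\Phi$ of the $\Phi_k$. We find $b=b(\lambda)$ such that
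$$
\tilde\Phi(\lambda x,\lambda^{2sm}S)=b\,\tilde\Phi(x,b^{m-1}S)
\qquad\text{for all }x,S .
$$
The pairs $(\log\lambda,\log b)$ with this property form a closed subgroup of
$\mathbb R^2$ that projects onto the first axis. Such a subgroup contains a line
$b=\lambda^{-\theta}$.

Differentiating along this line at $x=0$ gives
$\theta\,\tilde\sigma(0,S)=(1-m)(\theta-q)S$. By \eqref{sig0},
$\theta_-\le\theta\le\theta_+$. With $\beta=1/((1-m)(\theta-q))$ the invariance
reads
$$
\tilde\Phi(x,S)=S^{\beta\theta}\,\tilde\Phi(xS^\beta,1).
$$
Applying $L$ we get \eqref{sss} with $\lambda=1$ and $f=\tilde\phi(\cdot,1)$. This
profile is admissible and comparable to $(1+r)^{-\gamma}$. Since
$(1-m)\theta_-=\kappa+2sm$, the bounds on $\theta$ imply \eqref{betab}. As
$\beta\ne0$, the functions $b\,\tilde\Phi(x,b^{m-1}(T-t))$, $b>0$, are exactly
the potentials $U^*_\lambda$ of the $u^*_\lambda$.

\medskip
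\noindent$\bullet$ {\sl Convergence.} Apply Theorem \ref{t.uniq} to $u$ and to
$u^*_1$, and eliminate $\Phi$. This gives $\lambda$ with $U/U^*_\lambda\to1$
uniformly as $t\to T$. Let $S=T-t$ and $0<\ve<1/2$. Since $t^{-1/(1-m)}u$ is
nonincreasing,
$$
(1-o(1))\,\frac{U(t)-U(t+\ve S)}{\ve S}\le w(t)
\le(1+o(1))\,\frac{U(t-\ve S)-U(t)}{\ve S}.
$$
We have $U^*_\lambda\asymp S(u^*_\lambda)^m$, and
$|\partial_t\log u^*_\lambda|\le C/S$ because $f$ is admissible. So both
quotients equal $(1+O(\ve)+o(1))(u^*_\lambda)^m$, uniformly in $x$. Letting
$t\to T$ and then $\ve\to0$ proves Theorem \ref{thm2}.

\medskip
\noindent$\bullet$ {\sl Uniqueness.} Apply Theorem \ref{thm2} to
$(T-t)^{\alpha'}g(x(T-t)^{\beta'})$. Comparing maxima gives $\alpha'=\alpha$, and
comparing masses gives $\beta'=\beta$. The supremum of the relative error is then
independent of $t$, so it is zero. This completes the proof of Theorem
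\ref{thm1}. \qed

\section{Aleksandrov's principle for spheres}\label{s.alek}

\noindent{\bf I. \sc Setting.} Let $B$ be a ball with centre $x_B$ and radius
$r_B$. Let $x^*$ be the inverse point of $x$, and $\chi=r_B/|x-x_B|$. For
potentials and for densities we put
$$
U^*=\chi^nU(x^*),\qquad u^\sharp=\chi^{N+2s}u(x^*),
$$
so that $L(U^*)=(LU)^\sharp$. If $U$ solves \eqref{PE}, then $m>m_s$ gives
\begin{equation}\label{super}
U^*_t=-\chi^{\,n-m(N+2s)}(u^\sharp)^m\ge-(u^\sharp)^m\qquad\text{in }B .
\end{equation}
Call $E$ \emph{odd} if $E^*=-E$. For $g$ defined on $B$ and extended by zero,
$\cG g=Ig-(Ig)^*$ is odd and $L\cG g=g$ in $B$. For the unit ball the kernel of
$\cG$ is a positive multiple of
\begin{equation}\label{green}
|x-z|^{-n}-\big(|x-z|^2+(1-|x|^2)(1-|z|^2)\big)^{-n/2}.
\end{equation}

We use the following maximum principle. Let $E(x,t)$ be odd. Assume that outside
$B$ it is continuous, $C^1$ in $t$ and uniformly small at infinity, and that $LE$
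is defined pointwise outside $\bar B$. Suppose that
\begin{equation}\label{MP}
LE>0\ \Longrightarrow\ E_t\le0\qquad\text{in }B\setminus\{x_B\}.
\end{equation}
Then the inequality $E\le0$ in $B$ is preserved in time.

To see this, let $-E$ have a positive maximum $e$ over $\ren\setminus B$ at $x$.
Let $\psi$ be the odd function equal to $e$ outside $B$; clearly $L\psi(x)>0$.
The odd function $\psi+E$ is nonnegative outside $B$ and vanishes at $x$. Folding
the integral over $B$ onto the exterior gives $L(\psi+E)(x)\le0$, as in
\cite{CLZ}. So $LE(x)<0$ and $LE(x^*)>0$, and \eqref{MP} yields $-E_t(x)\le0$.
Hence a positive maximum of $-E$ cannot grow.

\medskip
\noindent{\bf II. \sc The reflection inequality.}

\begin{thm}\label{t.alek}
Let $u$ solve \eqref{eq}--\eqref{data}. There is $\varrho_0>0$ with the following
property. Let $B$ be a ball at distance at least $2$ from the origin, whose image
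$\hat B$ under $x\mapsto x/|x|^2$ has radius $\varrho\le\varrho_0$. Then
$U\le U^*$ in $B$ for $T/2\le t<T$.
\end{thm}

\pf By \eqref{super}, $U-U^*$ satisfies \eqref{MP}. So it suffices to treat
$t=T/2$. Constants below do not depend on $B$.

For $T/4\le t\le T/2$ we have $u\le C|x|^{-\gamma}$ by Proposition \ref{p.tail}.
Hence $mu^{m-1}\ge c_1|x|^{2s+\kappa}$. Also $u\ge2c_0>0$ in the unit ball. Fix a
smooth $g\not\equiv0$ supported in $\{1/2<|x|<1\}$, with $0\le g\le c_0$. Define
$\psi_0=|x|^{-n}$ and $\psi_i=\cG(|x|^{-2s-\kappa}\psi_{i-1})$, and fix an integer
$l\ge2/\kappa$. We claim that for small $\varrho$
\begin{equation}\label{claims}
u^\sharp-g^\sharp\ge u\ \text{ on }{\rm supp}\,g^\sharp,\qquad
\psi_l\le C\varrho^{\kappa}\,\cG(g^\sharp)\ \text{ in }B .
\end{equation}

Both statements are invariant under the Kelvin transform in the unit sphere. So
we check them in $\hat B$, with variable $\xi$. Let
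$\Delta={\rm dist}(\xi,\partial\hat B)/\varrho$. Then $|\xi|\ge\varrho\Delta$,
because $0\notin\hat B$. The support of $g^\sharp$ now lies within $C\varrho^2$
of the centre of $\hat B$. There $u^\sharp-g^\sharp\ge c\varrho^{-N-2s}$, while
$u\le C|\xi|^{\kappa-2s}\le C\varrho^{\kappa-2s}$. This is the first claim.

The recursion becomes $\psi_0=1$, $\psi_i=\cG(|\xi|^{\kappa-2s}\psi_{i-1})$. The
kernel \eqref{green} is at most $C|x-z|^{-n}\min\{1,\Delta(x)\Delta(z)|x-z|^{-2}\}$.
Integration over dyadic shells about $x$, and scaling, give for $0\le e\le1$
$$
\cG\big((\varrho\Delta)^{\kappa-2s}\Delta^e\big)
\le C\varrho^\kappa\Delta^{\min\{1,\,e+\kappa/2\}}.
$$
Hence $\psi_l\le C\varrho^\kappa\Delta$. On the other hand
$\cG(g^\sharp)=(Ig)^*-Ig\ge c\Delta$, by \eqref{green} with $z$ outside the ball.
This proves \eqref{claims}.

Now put
$$
G=C_1\sum_{i=1}^l\frac{\big(c_1(T/2-t)\big)^{l-i}}{(l-i)!}\,\psi_i,\qquad
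E=U-U^*+\cG(g^\sharp)-G .
$$
In $B$ we have $0\le-G_t\le c_1|x|^{2s+\kappa}LG$. At $t=T/4$,
$E\le\cG u-G\le C\psi_1-G\le0$ if $C_1$ is large.

Suppose $LE>0$ at a point of $B$, that is, $u-u^\sharp+g^\sharp>LG$. By
\eqref{claims}, $g^\sharp=0$ there. By \eqref{super} and concavity,
$$
(U-U^*)_t\le-mu^{m-1}(u-u^\sharp)\le-c_1|x|^{2s+\kappa}LG\le G_t .
$$
So \eqref{MP} holds. At $t=T/2$ we get $U-U^*\le C_1\psi_l-\cG(g^\sharp)$, which
is $\le0$ for small $\varrho$. \qed

\noindent{\bf III. \sc Proof of Proposition \ref{p.sym}.} The theorem covers all
balls that do not meet $B_{A}(0)$, for some $A$. Let $|x|\ge2A$, $z\ne x$ and
$0<e<\min\{1,(|x|-A)/(|z|+A)\}$. The ball $\{y:|y-x|<e|y-z|\}$ does not meet
$B_A(0)$, and for it $x^*=z$ and $\chi(x)=1/e$. So $U(x)\le e^{-n}U(z)$, which
gives \eqref{sym} for $|x|\ge2A$.

Apply the theorem again with the origin moved to $5e_1$. The two applications
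together cover all balls of some small radius $\varrho_1$. Any two distinct
points $x,z$ are inverse with respect to such a ball containing $x$, and
$\chi(x)\le1+|x-z|/\varrho_1$. Thus $\log U$ is Lipschitz in $x$, uniformly for
$T/2\le t<T$. This extends \eqref{sym} to $|x|\le2A$. \qed

\section*{Appendix. Proof of Proposition \ref{p.tail}}

Let $p=1/m$ and $\|G\|=\|G\|_p+\|G\|_\infty$. Since $np>N$, the Riesz kernel
belongs to $L^1+(L^p\cap L^\infty)$. So $\|I(G^p)\|\le C\|G\|^p$ for $G\ge0$.
Choose $A$ such that the mass in $B_{|x|/2}(0)$ contributes at most
$\frac A2|x|^{-n}$ to $U(x,t)$, for all $t$. Take times $\tau_1=0$,
$\tau_{i+1}=\tau_i+ci^{-2}$, increasing to $t_1/2$, and radii $R_i=2^iR_0$. We
show by induction that
$$
U(x,\tau_i)\le A|x|^{-n}+G_i(x)\quad\text{for }|x|\ge R_i,\qquad
\|G_i\|\le\ve\,2^{-ni}.
$$
For $i=1$ take $G_1=I(u_0\mathbf 1_{\{|x|\ge R_0\}})$, whose norm tends to $0$ as
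$R_0\to\infty$. If the claim holds for $i$, then \eqref{BC} gives
$u(\tau_{i+1})\le Ci^{2p}(|x|^{-\gamma}+G_i^p)$ for $|x|\ge R_i$. Hence, for
$|x|\ge R_{i+1}$,
$$
U(x,\tau_{i+1})\le\big(\tfrac A2+Ci^{2p}R_i^{-\kappa}\big)|x|^{-n}
+Ci^{2p}\,I(G_i^p).
$$
Let $G_{i+1}$ be the last term. The induction closes if we take $\ve$ small and
then $R_0$ large.

Since $U$ decreases in time, we may use the $i$-th bound on
$R_i\le|x|\le R_{i+1}$ for all $t\ge t_1/2$. This gives $U\le C(1+|x|)^{-n}$. The
bound on $u$ follows from \eqref{BC}, and the limit of $|x|^nU$ from
$\gamma>N$. \qed

\section*{Comments and open questions}

\noindent$\bullet$ Theorem \ref{thm2} gives exact extinction rates. The maximum
of $u$ is asymptotic to a multiple of $(T-t)^\alpha$, and the mass to a multiple
of $(T-t)^{\alpha-N\beta}$. By \eqref{betab}, $\beta$ is of order $1/(m_c-m)$ as
$m\to m_c$.

\noindent$\bullet$ By the smoothing effect of \cite{PQRV}, Theorem \ref{thm2}
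also holds for nonnegative data in $L^1\cap L^p$ with $p>N(1-m)/2s$.

\noindent$\bullet$ The range $0<m<m_s$ is not covered. There $\kappa>2s$, and both
the kernel ordering that follows from \eqref{near} and inequality \eqref{super}
are lost.

\noindent$\bullet$ The proof gives no rate of convergence and no formula for
$\lambda$ in terms of $u_0$. It uses $s<1$, since the gain in \eqref{gain} comes
from the nonlocal kernel.

\end{document}
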